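\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Co}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\KKn}{KK_{\mathrm{nuc}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Quasidiagonal traces on $K$-nuclear $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gabe proved that faithful, amenable traces on separable, exact $C^\ast$-algebras in the UCT class are quasidiagonal, and a recent preprint of Lin removes the UCT for simple, unital, nuclear $C^\ast$-algebras. We show that a separable, exact, $K$-nuclear $C^\ast$-algebra with a faithful, amenable trace has a trace preserving embedding into a simple, unital, nuclear $C^\ast$-algebra. Combined with Lin's theorem, this replaces the UCT by $K$-nuclearity in Gabe's theorem, and shows that every trace on every nuclear $C^\ast$-algebra is quasidiagonal. We also prove that exactness cannot be omitted, even for $C^\ast$-algebras which are $KK$-equivalent to $\mathbb C$.
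\end{abstract}

\maketitle

\section{Introduction}

Quasidiagonality of traces, introduced by N.~Brown in \cite{Bro}, is one of the points at which the universal coefficient theorem (UCT) enters the Elliott classification programme. Quasidiagonal traces are amenable, and Brown asked whether the converse holds (see also \cite[Problem X]{STW}). Tikuisis, White and Winter \cite{TWW} proved that it does for faithful traces on separable, nuclear $C^\ast$-algebras satisfying the UCT. Gabe \cite[Theorem 3.7]{Gab} weakened nuclearity to exactness. Schafhauser then found a short proof of Gabe's theorem \cite{Sch1}, and showed that the $C^\ast$-algebras it covers embed into simple AF algebras \cite{Sch2}.

Further positive results came from homotopy. Brown, Carri\'on and White \cite{BCW} treated all amenable traces on cones, with no exactness assumption, and Neagu \cite{Nea} proved a form of homotopy invariance for exact $C^\ast$-algebras. Two recent preprints have changed the picture. Ozawa \cite{Oza} showed that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal, so Brown's question has a negative answer in general. In the positive direction, Lin \cite[Theorem 1.3]{Lin26} states that every trace on a separable, simple, unital, nuclear $C^\ast$-algebra is quasidiagonal, without the UCT.

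Lin's theorem concerns simple algebras, so it contains neither the theorem of Tikuisis, White and Winter nor that of Gabe. Since quasidiagonality of traces passes to subalgebras, one would like to embed a given algebra into a simple, nuclear one while keeping the trace. The embedding theorem of \cite{Sch2} does this, but only in the UCT class.

We prove such an embedding theorem under Skandalis' condition of $K$-nuclearity \cite{Ska}, which holds for all separable, nuclear $C^\ast$-algebras and for all $C^\ast$-algebras in the UCT class. \emph{A separable, exact, $K$-nuclear $C^\ast$-algebra with a faithful, amenable trace embeds, preserving the trace, into a separable, simple, unital, nuclear $C^\ast$-algebra with a unique trace} (Theorem \ref{t:embed}). The idea is to apply Schafhauser's theorem to the cone, where the UCT is automatic. This places the algebra in the multiplier algebra of a simple AF algebra. The corona is purely infinite, and there Kirchberg's classification theorem, which does not need the UCT, lets us enlarge the image to a simple, nuclear algebra.

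Together with Lin's theorem this gives our main result, Theorem \ref{t:main}. \emph{Faithful, amenable traces on separable, exact, $K$-nuclear $C^\ast$-algebras are quasidiagonal, and so are all traces on all nuclear $C^\ast$-algebras.} This contains both Gabe's theorem and Lin's. It also answers the Blackadar--Kirchberg problem \cite{BK} for nuclear $C^\ast$-algebras with a faithful trace, and for separable, simple, nuclear $C^\ast$-algebras, including the stably projectionless ones.

One may also ask whether Gabe's theorem needs exactness. Ozawa's theorem does not decide this, since it does not provide an example in the UCT class, and the result for cones suggests that it might not. We show that it does. \emph{There is a separable, unital $C^\ast$-algebra which is $KK$-equivalent to $\mathbb C$, has a faithful, amenable trace, and is not quasidiagonal} (Theorem \ref{t:example}).

Lin's theorem is taken from a preprint, and we use it as stated without reproving it. It is needed only for Theorem \ref{t:main} and Corollary \ref{c:BK}. All other results of this paper are independent of it. We do not settle the statement one would most like to have, namely that every amenable trace on an exact $C^\ast$-algebra is quasidiagonal. The last section describes what is missing.

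\section{Nuclear maps into corona algebras}

\subsection{The basics}

The symbol $\otimes$ denotes the minimal tensor product. For a $C^\ast$-algebra $I$ we write $\M(I)$ for the multiplier algebra and $\Co(I)=\M(I)/I$ for the corona. A $\ast$-homomorphism is \emph{full} if the image of each non-zero element generates the codomain as a closed ideal. Full maps are injective.

For $A$ separable and $D$ $\sigma$-unital, Skandalis \cite{Ska} defined a group $\KKn(A,D)$ with a natural map to $KK(A,D)$. A nuclear $\ast$-homomorphism $\phi$ has a class in $\KKn(A,D)$, which is mapped to its usual $KK$-class $[\phi]$.

\begin{definition}[\cite{Ska}]
A separable $C^\ast$-algebra $A$ is \emph{$K$-nuclear} if $[\id_A]$ lies in the image of $\KKn(A,A)\to KK(A,A)$.
\end{definition}

We use the following facts from \cite[Section 3]{Ska}. If $A$ is $K$-nuclear, then $\KKn(A,D)\to KK(A,D)$ is bijective for every $D$. Separable, nuclear $C^\ast$-algebras are $K$-nuclear, and $K$-nuclearity is preserved by $KK$-equivalence and by finite direct sums. Hence it is preserved by unitisation, and it holds throughout the UCT class.

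Two $\ast$-homomorphisms $\phi,\psi\colon A\to D$, with $D$ unital, are \emph{asymptotically unitarily equivalent} if there is a norm continuous path $(u_t)_{t\geq 0}$ of unitaries in $D$ with $u_t\phi(a)u_t^\ast\to\psi(a)$ for all $a\in A$. The next theorem is due to Kirchberg. For a proof see \cite[Theorems A and B, and Chapter 9]{Gab2}.

\begin{theorem}\label{t:kirchberg}
Let $A$ be separable, unital and exact, and let $D$ be unital and properly infinite.
\begin{itemize}
\item[$(1)$] Every element of $\KKn(A,D)$ which takes $[1_A]_0$ to $[1_D]_0$ is the class of a unital, full, nuclear $\ast$-homomorphism.
\item[$(2)$] If $D$ is simple and purely infinite, then two unital, injective, nuclear $\ast$-homomorphisms $A\to D$ with the same class in $\KKn(A,D)$ are asymptotically unitarily equivalent.
\end{itemize}
\end{theorem}

\subsection{Factoring through nuclear $C^\ast$-algebras}

In a corona algebra, the equivalence in part $(2)$ can be implemented by a single unitary. This is a standard argument (compare \cite{PW} for the Calkin algebra), which we include for the reader's convenience.

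\begin{lemma}\label{l:corona}
Let $A$ and $I$ be separable $C^\ast$-algebras. Asymptotically unitarily equivalent $\ast$-homomorphisms $\phi,\psi\colon A\to\Co(I)$ are unitarily equivalent.
\end{lemma}

\begin{proof}
Sampling the path finely, we obtain unitaries $v_n\in\Co(I)$ with $\|v_{n+1}-v_n\|\to0$ and $\|v_n\phi(a)-\psi(a)v_n\|\to0$ for all $a\in A$. Let $V_n\in\M(I)$ be contractive lifts. Let $(a_j)$ be dense in $A$, and let $x_j,y_j\in \M(I)$ lift $\phi(a_j),\psi(a_j)$. Let $Y_n$ be the finite set of all elements
\[
x_j,\quad y_j,\quad V_m,\quad V_m^\ast,\quad V_mx_j-y_jV_m,\quad V_m^\ast V_l-1,\quad V_mV_l^\ast-1
\]
with $j,l,m\leq n+1$. Choose a quasicentral approximate identity $0=e_0\leq e_1\leq\cdots$ of $I$ with $e_{n+1}e_n=e_n$. After passing to a subsequence, the elements $f_n=(e_n-e_{n-1})^{1/2}$ satisfy
\begin{equation}\label{e:qc}
\|[f_n,y]\|<2^{-n},\qquad \|f_ny\|<\|y+I\|+2^{-n},\qquad y\in Y_n,\ n\geq2.
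\end{equation}
We have $\sum_n f_n^2=1$ strictly, and $f_nf_m=0$ when $|n-m|>1$. A series $\sum_{|n-m|\leq1}f_nr_{n,m}f_m$ with $r_{n,m}\in\M(I)$ splits into finitely many series with mutually orthogonal terms. So it converges to an element of $I$ whenever its terms tend to zero in norm.

Put $V=\sum_nf_nV_nf_n\in\M(I)$. Working modulo $I$ and using \eqref{e:qc}, we get
\begin{align*}
Vx_j-y_jV&\equiv\sum_nf_n(V_nx_j-y_jV_n)f_n\equiv0,\\
V^\ast V-1&\equiv\sum_{|n-m|\leq1}f_n^2(V_n^\ast V_m-1)f_m^2\equiv0,
\end{align*}
and in the same way $VV^\ast\equiv1$. Thus $V+I$ is a unitary conjugating $\phi$ to $\psi$.
\end{proof}

The next proposition is the only place where $K$-nuclearity is used.

\begin{proposition}\label{p:factor}
Let $I$ be a separable $C^\ast$-algebra such that $\Co(I)$ is simple and purely infinite. Let $A$ be separable, unital, exact and $K$-nuclear, and let $\beta\colon A\to\Co(I)$ be a unital, injective, nuclear $\ast$-homomorphism. Then $\beta(A)$ is contained in a separable, simple, nuclear, properly infinite $C^\ast$-subalgebra $P\subseteq\Co(I)$.
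\end{proposition}

\begin{proof}
Let $A'=A\otimes\mathcal O_\infty$, which is separable, exact and properly infinite. The unital inclusion $j\colon A\to A'$ is a $KK$-equivalence, so $A'$ is $K$-nuclear. We may therefore identify $\KKn$ with $KK$ when the first variable is $A$ or $A'$. Theorem \ref{t:kirchberg}(1) provides unital, full, nuclear $\ast$-homomorphisms
\[
\eta\colon A'\to A',\qquad \beta_1\colon A'\to\Co(I),
\]
with $[\eta]=[\id_{A'}]$ and $[\beta_1\circ j]=[\beta]$. By Theorem \ref{t:kirchberg}(2) and Lemma \ref{l:corona}, we may conjugate $\beta_1$ by a unitary and assume that $\beta_1\circ j=\beta$.

Suppose that a unital, injective, nuclear $\ast$-homomorphism $\beta_n\colon A'\to\Co(I)$ has been constructed. Then $\beta_n\circ\eta$ has the same properties and the same class. By the same two results, some unitary conjugate $\beta_{n+1}$ of $\beta_n$ satisfies $\beta_{n+1}\circ\eta=\beta_n$.

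The algebras $P_n=\beta_n(A')$ increase and contain $\beta(A)$. Let $P$ be the closure of their union, which is separable and properly infinite. The inclusion $P_n\subseteq P_{n+1}$ equals $\beta_{n+1}\circ\eta\circ\beta_n^{-1}$, so it is full and nuclear. Fullness shows that $P$ is simple. A finite subset of $P_n$ is approximately fixed by a composition of contractive c.p.\ maps $P_n\to M_k\to P$, and the first map extends to $P$ by Arveson's theorem. Hence $P$ is nuclear.
\end{proof}

\section{Quasidiagonal traces on $K$-nuclear $C^\ast$-algebras}

By a trace we mean a tracial state. A trace $\tau$ on $A$ is \emph{quasidiagonal} if there are contractive c.p.\ maps $\phi_i\colon A\to M_{m(i)}$, indexed by a directed set, such that
\[
\mathrm{tr}(\phi_i(a))\to\tau(a),\qquad \|\phi_i(ab)-\phi_i(a)\phi_i(b)\|\to0,\qquad a,b\in A.
\]
It is \emph{amenable} if this holds with the operator norm replaced by the normalised Hilbert--Schmidt norm. The algebra $A$ is \emph{quasidiagonal} if there is such a net which is asymptotically multiplicative and asymptotically isometric in the operator norm.

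We use the following facts from \cite{Bro} and \cite{BO}. Amenable traces form a weak$^\ast$ closed, convex set, and every trace on a nuclear $C^\ast$-algebra is amenable. A trace is amenable, or quasidiagonal, exactly when its extension to the unitisation is. A $C^\ast$-algebra with a faithful, quasidiagonal trace is quasidiagonal.

Let $\Q$ be the universal UHF algebra, with trace $\tau_\Q$. We need two more results. The second is a special case of Schafhauser's embedding theorem, which itself builds on \cite{TWW} and \cite{Gab}.

\begin{proposition}[{\cite[Lemma 3.3]{Dad}}, see {\cite[Proposition 3.1]{Gab}}]\label{p:dadarlat}
Every c.p.\ map from an exact $C^\ast$-algebra into $\ell^\infty(\Q)$ is nuclear.
\end{proposition}

\begin{theorem}[{\cite[Theorem D]{Sch2}}]\label{t:schafhauser}
Let $T$ be a separable, unital, exact $C^\ast$-algebra satisfying the UCT, with $K_0(T)=\mathbb Z[1_T]_0$, and let $\tau_T$ be a faithful, amenable trace on $T$. Then there is a unital embedding $\iota\colon T\to\Q$ with $\tau_\Q\circ\iota=\tau_T$.
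\end{theorem}

A trace on a $C^\ast$-algebra $I$ extends uniquely to a trace on $\M(I)$, and the extension is faithful if the original trace is. The following proposition needs no $KK$-theoretic assumption on $A$.

\begin{proposition}\label{p:multiplier}
Let $A$ be a separable, unital, exact $C^\ast$-algebra with a faithful, amenable trace $\tau$. Then there are a simple, non-unital AF algebra $I$ with a unique trace $\tau_I$, and a unital, nuclear $\ast$-homomorphism $\theta\colon A\to\M(I)$, such that
\begin{itemize}
\item[$(1)$] $\Co(I)$ is simple and purely infinite,
\item[$(2)$] $\tau_I\circ\theta=\tau$,
\item[$(3)$] the induced map $A\to\Co(I)$ is injective.
\end{itemize}
\end{proposition}

\begin{proof}
Let $T=\{f\in C([0,1],A):f(0)\in\mathbb C1_A\}$. This algebra is exact and homotopy equivalent to $\mathbb C$, so it satisfies the UCT and $K_0(T)=\mathbb Z[1_T]_0$. The trace $\tau_T(f)=\int_0^1\tau(f(s))\,ds$ is faithful. It is amenable, being a limit of convex combinations of the amenable traces $\tau\circ\mathrm{ev}_s$. Let $\iota\colon T\to\Q$ be given by Theorem \ref{t:schafhauser}. Writing $s$ for the identity function on $[0,1]$, put
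\[
h=\iota(s\otimes1_A),\qquad I=\overline{h\Q h}.
\]
Then $I$ is a simple AF algebra, and it is non-unital because $h$ has spectrum $[0,1]$. The sequence $(h^{1/n})$ is an approximate identity of $I$, and $\tau_\Q(h^{1/n})\to1$. So $\tau_I=\tau_\Q|_I$ is a trace. It is the only one, since $I$ is a full hereditary subalgebra of $\Q$.

Let $(p_n)$ be an increasing approximate identity of projections in $I$. Then $\tau_I(p_m-p_n)\leq1-\tau_I(p_n)\to0$ for $m>n$. Projections in $I$ are compared by $\tau_I$. Hence, for each non-zero $x\in I_+$, we have $p_m-p_n\precsim x$ whenever $m>n$ and $n$ is large. This says that $I$ has continuous scale. A separable, simple, non-unital, non-elementary $C^\ast$-algebra with continuous scale has a simple, purely infinite corona \cite{Lin91,Lin04}, which gives $(1)$.

The map $\iota$ takes $C_0((0,1],A)$ non-degenerately into $I$, and so extends to the multiplier algebras. Restricting the extension to the constant functions gives a unital $\ast$-homomorphism $\theta\colon A\to\M(I)$ with
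\[
\theta(a)g(h)=g(h)\theta(a)=\iota(g\otimes a),\qquad g\in C_0(0,1],\ a\in A.
\]
Thus $\tau_I(\theta(a))=\lim_n\tau_T(s^{1/n}\otimes a)=\tau(a)$, which is $(2)$. For every contraction $g\in C_0(0,1]$ we have
\[
\|\theta(a)(1-h^{1/n})\|\geq\|(1-s^{1/n})g\|\,\|a\|,
\]
and so $\|\theta(a)(1-h^{1/n})\|\geq\|a\|$. If $\theta(a)\in I$, the left hand side tends to zero. This proves $(3)$.

It remains to see that $\theta$ is nuclear. Choose compactly supported functions $g_n,\chi_n\colon(0,1]\to[0,1]$, all continuous, with $\sum_ng_n^2=1$ and $\chi_ng_n=g_n$. Then $\sum_n g_n(h)^2=1$ strictly in $\M(I)$, and $\theta$ is the composition of the c.p.\ maps
\begin{align*}
A&\to\ell^\infty(\Q),& a&\mapsto(\iota(\chi_n\otimes a))_n,\\
\ell^\infty(\Q)&\to\M(I),& (y_n)_n&\mapsto\textstyle\sum_ng_n(h)y_ng_n(h).
\end{align*}
The first of these is nuclear by Proposition \ref{p:dadarlat}.
\end{proof}

\begin{lemma}\label{l:step}
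Let $A$ be a separable, unital, exact, $K$-nuclear $C^\ast$-algebra with a faithful, amenable trace $\tau$. Then there are a separable, unital, nuclear $C^\ast$-algebra $A_1$ with a unique trace $\tau_1$, which is faithful, and a unital, full $\ast$-homomorphism $\theta\colon A\to A_1$ with $\tau_1\circ\theta=\tau$.
\end{lemma}

\begin{proof}
Take $I$ and $\theta$ from Proposition \ref{p:multiplier}. The induced map $\beta\colon A\to\Co(I)$ is unital, injective and nuclear. Let $P\supseteq\beta(A)$ be given by Proposition \ref{p:factor}, and let $A_1\subseteq\M(I)$ be the preimage of $P$. Then $\theta(A)\subseteq A_1$, and the extension
\[
0\to I\to A_1\to P\to0
\]
shows that $A_1$ is separable and nuclear.

The trace $\tau_1=\tau_I|_{A_1}$ is faithful, and $\tau_1\circ\theta=\tau$. Any trace on $A_1$ is the sum of the canonical extension of its restriction to $I$ and a positive tracial functional factoring through $P$. The first summand is a multiple of $\tau_1$. The second vanishes because $P$ is properly infinite. So $\tau_1$ is the only trace.

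Let $a\in A$ be non-zero, and let $J$ be the closed ideal of $A_1$ generated by $\theta(a)$. Since $I$ is simple and essential in $A_1$, we have $I\subseteq J$. Since $\beta(a)\neq0$ and $P$ is simple, $J/I=P$. Hence $J=A_1$.
\end{proof}

\begin{theorem}\label{t:embed}
Let $A$ be a separable, exact, $K$-nuclear $C^\ast$-algebra with a faithful, amenable trace $\tau$. Then there are a separable, simple, unital, nuclear $C^\ast$-algebra $B$ with a unique trace $\tau_B$, and an embedding $\phi\colon A\to B$ with $\tau_B\circ\phi=\tau$.
\end{theorem}

\begin{proof}
If $A$ is non-unital, then the hypotheses pass to its unitisation, so we may assume that $A$ is unital. The algebra $A_1$ of Lemma \ref{l:step} is nuclear, and so it satisfies the hypotheses of that lemma again. Iterating gives unital, full, trace preserving maps
\[
A\to A_1\to A_2\to\cdots,
\]
where each $A_n$ is separable and nuclear and has a unique trace. The limit $B$ is separable, unital and nuclear, and has a unique trace. It is simple because the connecting maps are full.
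\end{proof}

\begin{corollary}\label{c:equiv}
The following statements are equivalent.
\begin{itemize}
\item[$(i)$] If a separable, simple, unital, nuclear $C^\ast$-algebra has a unique trace, then this trace is quasidiagonal.
\item[$(ii)$] Every faithful, amenable trace on a separable, exact, $K$-nuclear $C^\ast$-algebra is quasidiagonal.
\item[$(iii)$] Every trace on a nuclear $C^\ast$-algebra is quasidiagonal.
\end{itemize}
\end{corollary}

\begin{proof}
For $(i)\Rightarrow(ii)$, compose quasidiagonal approximations of $\tau_B$ with the embedding of Theorem \ref{t:embed}. The implication $(iii)\Rightarrow(i)$ is trivial.

For $(ii)\Rightarrow(iii)$, let $\tau$ be a trace on a nuclear $C^\ast$-algebra $A$, which we may take to be unital. It suffices to treat the induced trace on the quotient by the ideal $\{a:\tau(a^\ast a)=0\}$. This quotient is nuclear, so we may assume that $\tau$ is faithful. Any finite subset of $A$ lies in a separable, nuclear subalgebra $A_0$ containing $1_A$, and $\tau|_{A_0}$ is quasidiagonal by $(ii)$. The approximating maps extend from $A_0$ to $A$ by Arveson's theorem.
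\end{proof}

We now invoke Lin's result.

\begin{theorem}[{\cite[Theorem 1.3]{Lin26}}]\label{t:lin}
Every trace on a separable, simple, unital, nuclear $C^\ast$-algebra is quasidiagonal.
\end{theorem}

\begin{theorem}\label{t:main}
A trace $\tau$ on a $C^\ast$-algebra $A$ is quasidiagonal in each of the following cases:
\begin{itemize}
\item[$(a)$] $A$ is separable, exact and $K$-nuclear, and $\tau$ is faithful and amenable;
\item[$(b)$] $A$ is nuclear.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem \ref{t:lin} gives statement $(i)$ of Corollary \ref{c:equiv}.
\end{proof}

\begin{corollary}\label{c:BK}
Nuclear $C^\ast$-algebras with a faithful trace are quasidiagonal. So are separable, simple, stably finite, nuclear $C^\ast$-algebras, unital or not.
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{t:main}$(b)$. For the second we argue as for \cite[Corollary B]{TWW}. Such an algebra $A$ has a non-zero, densely defined, lower semicontinuous trace. Hence some non-zero hereditary subalgebra $A_0$ has a tracial state, which is faithful by simplicity. So $A_0$ is quasidiagonal, and $A$ embeds into $A\otimes\mathcal K\cong A_0\otimes\mathcal K$.
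\end{proof}

\section{Traces on non-exact $C^\ast$-algebras}

The goal of this section is to show that exactness cannot be removed from Gabe's theorem, and hence not from Theorem \ref{t:main}$(a)$.

\begin{theorem}\label{t:example}
There is a separable, unital $C^\ast$-algebra $E$ which is $KK$-equivalent to $\mathbb C$, has a faithful, amenable trace, and is not quasidiagonal. In particular, $E$ satisfies the UCT and has a faithful, amenable trace which is not quasidiagonal.
\end{theorem}

The representations $\pi_k$, the operators $b_i$ and the use of a Kazhdan projection below are adapted from Ozawa \cite{Oza}, whose work builds on that of Wassermann \cite{Was}. Ozawa's obstruction is an index. We remove all $KK$-theory by passing to a cone. We then cross by an automorphism which moves points along the cone, and this creates an obstruction of the dynamical kind found by Pimsner \cite{Pim}.

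Let $G=SL(3,\mathbb Z)$, which has property (T). List the primes as $r_0<r_1<\cdots$. Let $H_k$ be the space of complex functions with sum zero on the projective plane over $\mathbb F_{r_k}$, and let $\pi_k$ be the natural representation of $G$ on $H_k$. It preserves the real functions, and it is irreducible because the action is doubly transitive. By Bertrand's postulate, the dimensions $d_k=r_k^2+r_k$ satisfy
\[
d_k<d_{k+1}\leq4d_k.
\]
Put $H=\bigoplus_{k\geq0}H_k$ and $\pi=\bigoplus_k\pi_k$, and let $z_k$ be the projection onto $H_k$. Fix an isometry $t$ on $H$ which preserves real functions and satisfies $tH_k\subseteq H_{k+1}$.

In the hyperfinite $\mathrm{II}_1$ factor $\R$, choose projections $e_k$ of trace $5^{-k}$, and partial isometries $v_{k,1},\dots,v_{k,5}$ with
\[
v_{k,i}v_{k,i}^\ast=e_{k+1},\qquad\sum_{i=1}^5v_{k,i}^\ast v_{k,i}=e_k.
\]
Let $N=B(H)\mathbin{\overline\otimes}\R$. Define elements $\rho(g)$ and $b_1,\dots,b_5$ of $\ell^\infty(\mathbb Z,N)$ by
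\[
\rho(g)_k=\pi(g)z_k\otimes e_k,\qquad (b_i)_k=tz_k\otimes v_{k,i},\qquad k\geq0,
\]
with zero entries for $k<0$. Put $p=\rho(1)$, and let $\gamma$ be the shift $\gamma(x)_k=x_{k+1}$. Note that $b_i=\gamma(p)b_ip$. Let $D_0$ be the $C^\ast$-algebra generated by all $\gamma^j(\rho(g))$ and $\gamma^j(b_i)$ with $j\in\mathbb Z$. Set
\[
D=C_0((0,1],D_0),\qquad\alpha(x)(s)=\gamma(x(\sqrt s)),\qquad E_0=D\rtimes_\alpha\mathbb Z.
\]
We regard $D_0$ and $C_0(0,1]$ as commuting subalgebras of $\M(D)\subseteq\M(E_0)$. The canonical unitary $u\in\M(E_0)$ then satisfies
\[
uyu^\ast=\gamma(y),\qquad ufu^\ast=f(\sqrt{\,\cdot\,}),\qquad y\in D_0,\ f\in C_0(0,1].
\]
Finally, let $E_1=pE_0p$ and $E=E_1+\mathbb Cp$. These algebras are separable.

\begin{lemma}\label{l:KKtrace}
The algebra $E$ is $KK$-equivalent to $\mathbb C$ and has a faithful, amenable trace.
\end{lemma}

\begin{proof}
Since $D$ is contractible, the Pimsner--Voiculescu sequence in $KK$-theory \cite[Section 19.6]{Bla} shows that $E_0$ is $KK$-equivalent to $0$. The ideal of $E_0$ generated by $E_1$ contains $f\rho(g)$ and $fb_i$ for all $f\in C_0(0,1]$, as well as their images under all powers of $\alpha$. These elements generate $D$. So $E_1$ is a full corner of $E_0$, and it too is $KK$-equivalent to $0$.

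Define $\sigma\colon D\to L^\infty(0,1)\mathbin{\overline\otimes}N$ by $\sigma(x)(s)=x(s)_0$. We have $\sigma(\alpha^k(x))(s)=x(s^{2^{-k}})_k$, so the maps $\sigma\circ\alpha^k$, $k\in\mathbb Z$, are jointly faithful. The regular representation induced by $\sigma$ is therefore an embedding
\[
E_0\to L^\infty(0,1)\mathbin{\overline\otimes}N\mathbin{\overline\otimes}B(\ell^2(\mathbb Z)).
\]
It takes $E_1$ into the corner given by the diagonal projection $\sum_k1\otimes p_k\otimes e_{k,k}$. This projection has finite trace $\sum_{k\geq0}d_k5^{-k}$. So the corner is an injective von Neumann algebra with a faithful, normal tracial state, and this state is amenable \cite[Section 6.2]{BO}.

If $E_1$ were unital, the trace would show that its unit is non-zero in $K_0(E_1)=0$. So $E$ is the unitisation of the non-unital algebra $E_1$. Thus $E$ is $KK$-equivalent to $\mathbb C$, and it embeds unitally into the above corner. The restricted trace is faithful and amenable.
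\end{proof}

\begin{lemma}\label{l:kazhdan}
There is a projection $q\in pD_0p\otimes B(H)$, commuting with every $1\otimes z_l$, such that
\begin{itemize}
\item[$(1)$] $q(1\otimes z_l)\neq0$ and $(\id\otimes\Tr)(q(1\otimes z_l))\leq d_l^{-1}p$ for all $l\geq0$,
\item[$(2)$] $\sum_{i=1}^5(b_i\otimes t)^\ast(\gamma\otimes\id)(q)(b_i\otimes t)\geq\frac14q$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $g\mapsto\rho(g)\otimes\pi(g)$ is a unitary representation of $G$ in $pD_0p\otimes B(H)$. By property (T), this $C^\ast$-algebra contains the projection $q$ onto the invariant vectors.

Let $\Omega_k=d_k^{-1/2}\sum_j\xi_j\otimes\xi_j$, where $(\xi_j)$ is a real orthonormal basis of $H_k$, and let $\omega_k$ be the projection onto $\mathbb C\Omega_k$. By Schur's lemma, $\pi_k\otimes\pi_l$ has no non-zero invariant vector when $k\neq l$, and its invariant subspace is $\mathbb C\Omega_k$ when $k=l$. After reordering the tensor factors, the $k$th coordinate of $q$ is thus $q_k=\omega_k\otimes e_k$ for $k\geq0$, and zero for $k<0$. It follows that $q$ commutes with $1\otimes z_l$, and that $q(1\otimes z_l)$ has only one non-zero coordinate, namely $q_l$. Since $(\id\otimes\Tr)(\omega_l)=d_l^{-1}z_l$, we obtain $(1)$.

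Extending $(t\xi_j)$ to a real orthonormal basis of $H_{k+1}$ shows that
\[
(t\otimes t)^\ast\Omega_{k+1}=(d_k/d_{k+1})^{1/2}\,\Omega_k.
\]
So for $k\geq0$, the $k$th coordinate of the left hand side of $(2)$ is
\[
\frac{d_k}{d_{k+1}}\,\omega_k\otimes\sum_{i=1}^5v_{k,i}^\ast e_{k+1}v_{k,i}=\frac{d_k}{d_{k+1}}\,q_k\geq\frac14q_k.
\]
For $k<0$ both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
By Lemma \ref{l:KKtrace}, it only remains to show that $E$ is not quasidiagonal.

Let $s$ denote the identity function on $(0,1]$, and put $h=sq\in E\otimes B(H)$. Choose a continuous $f\colon[0,1]\to[0,1]$ which vanishes on $[0,\frac12]$ and equals $1$ on $[\frac23,1]$. Then $\tilde f=f(\sqrt{\,\cdot\,})$ equals $1$ on $[\frac12,1]$. Choose a real valued $\chi\in C_0(0,1]$ with $\chi f=f$, and put $x_i=\chi u^\ast b_i$. Since $b_i=\gamma(p)b_ip$, we have $x_i\in E_1$. Moreover, $x_i^\ast(fy)x_i=\tilde f\,b_i^\ast\gamma(y)b_i$ for $y\in D_0$. As $f(h)=fq$ and $\tilde f(h)=\tilde fq$, Lemma \ref{l:kazhdan}(2) gives
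\begin{equation}\label{e:push}
\sum_{i=1}^5(x_i\otimes t)^\ast f(h)(x_i\otimes t)\geq\tfrac14\tilde f(h).
\end{equation}

Suppose that $E$ is quasidiagonal, and let $\phi_n\colon E\to M_{m(n)}$ be unital c.p.\ maps which are asymptotically multiplicative and asymptotically isometric. The unital c.p.\ maps $\phi_n\otimes\id$ on $E\otimes B(H)$ are asymptotically multiplicative on elementary tensors, and hence everywhere. Put
\[
h_n=(\phi_n\otimes\id)(h),\qquad w_{i,n}=\phi_n(x_i)\otimes t.
\]
Each $h_n$ is a positive contraction commuting with every $1\otimes z_l$. By \eqref{e:push}, for all large $n$ we have
\begin{equation}\label{e:pushn}
\sum_{i=1}^5w_{i,n}^\ast f(h_n)w_{i,n}\geq\tfrac14\tilde f(h_n)-\tfrac18.
\end{equation}
The element $h(1\otimes z_0)\in E\otimes B(H_0)$ has norm one. The maps $\phi_n$ induce an injective, hence completely isometric, $\ast$-homomorphism into $\prod_n M_{m(n)}/\bigoplus_n M_{m(n)}$. So we may fix an $n$ for which \eqref{e:pushn} holds and $\|h_n(1\otimes z_0)\|\geq\frac12$.

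Let $\lambda_l=\|h_n(1\otimes z_l)\|$. We claim that $\lambda_l\geq\frac12$ for all $l$. Suppose that this holds for some $l$, and let $\xi\in\mathbb C^{m(n)}\otimes H_l$ be a unit vector with $h_n\xi=\lambda_l\xi$. Then $\tilde f(h_n)\xi=\xi$, so \eqref{e:pushn} shows that $f(h_n)w_{i,n}\xi\neq0$ for some $i$. The vector $w_{i,n}\xi$ lies in $\mathbb C^{m(n)}\otimes H_{l+1}$, and $f$ vanishes on $[0,\frac12]$. Hence $\lambda_{l+1}>\frac12$, and the claim follows by induction.

On the other hand, Lemma \ref{l:kazhdan}(1) gives
\[
\lambda_l\leq(\Tr\otimes\Tr)(h_n(1\otimes z_l))=\Tr\Big(\phi_n\big((\id\otimes\Tr)(h(1\otimes z_l))\big)\Big)\leq\frac{m(n)}{d_l}.
\]
The right hand side tends to zero as $l\to\infty$, which is a contradiction.
\end{proof}

\section{Faithfulness and $K$-nuclearity assumptions}

Exact $C^\ast$-algebras need not be $K$-nuclear \cite{Ska}, so Theorem \ref{t:main} leaves Brown's question open for exact $C^\ast$-algebras in general. We show that removing $K$-nuclearity from case $(a)$ and removing faithfulness from it are the same problem. The equivalence of $(i)$ and $(ii)$ below is known (see \cite{STW}).

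\begin{proposition}
The following statements are equivalent.
\begin{itemize}
\item[$(i)$] All amenable traces on exact $C^\ast$-algebras are quasidiagonal.
\item[$(ii)$] All faithful, amenable traces on separable, exact $C^\ast$-algebras are quasidiagonal.
\item[$(iii)$] All amenable traces on separable, exact, $K$-nuclear $C^\ast$-algebras are quasidiagonal.
\item[$(iv)$] All amenable traces on separable, exact $C^\ast$-algebras satisfying the UCT are quasidiagonal.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly $(i)\Rightarrow(ii)$ and $(i)\Rightarrow(iii)\Rightarrow(iv)$. To prove $(i)$, it suffices by \cite[Proposition 5.1]{Gab} and unitisation to consider an amenable trace $\tau$ on a separable, unital, exact $C^\ast$-algebra $A$.

$(ii)\Rightarrow(i)$: The quotient of $A$ by $\{a:\tau(a^\ast a)=0\}$ is exact. The induced trace on it is faithful, and it is amenable by \cite[Proposition 4.5]{Gab}. So the induced trace is quasidiagonal, and hence so is $\tau$.

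$(iv)\Rightarrow(i)$: Let $P$ be a unital Kirchberg algebra which is $KK$-equivalent to $C_0(\mathbb R)$, and put $J=A\otimes P\otimes\mathcal K$. Then $KK^1(A,J)$ contains an invertible element. Represent it by an extension
\[
0\to J\to F\xrightarrow{\ \kappa\ }A\to0
\]
with a contractive c.p.\ splitting $\psi\colon A\to F$. The algebra $F$ is exact, being a semisplit extension of exact algebras. It is $KK$-equivalent to $0$ by the six-term exact sequence. So by $(iv)$, the amenable trace $\tau\circ\kappa$ is quasidiagonal.

Let $\phi_n\colon F\to M_{m(n)}$ witness this. These maps induce a $\ast$-homomorphism from $F$ into the finite $C^\ast$-algebra $\prod_n M_{m(n)}/\bigoplus_n M_{m(n)}$. It vanishes on $J$, because $J$ contains a full, properly infinite projection. Hence the maps $\phi_n\circ\psi$ are asymptotically multiplicative, and they show that $\tau$ is quasidiagonal.
\end{proof}

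\begin{remark}
We do not know whether these statements hold. Let $A$ be separable, unital and exact with a faithful, amenable trace $\tau$, and let $\beta\colon A\to\Co(I)$ be the nuclear map coming from Proposition \ref{p:multiplier}. If $\beta(A)$ lies in some nuclear subalgebra of $\Co(I)$, then the preimage of that subalgebra in $\M(I)$ is a nuclear $C^\ast$-algebra containing $A$, to which $\tau$ extends. Theorem \ref{t:main}$(b)$ then shows that $\tau$ is quasidiagonal. So, given Lin's theorem, all four statements would follow if nuclear $\ast$-homomorphisms from separable, exact $C^\ast$-algebras into these coronas always had their range inside a nuclear subalgebra.
\end{remark}

\end{document}
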